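\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}\newcommand{\ph}{\varphi}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cC}{\mathcal C}\newcommand{\cV}{\mathcal V}\newcommand{\cL}{\mathcal L}
\newcommand{\sD}{\mathsf D}\newcommand{\tm}{\tilde\mu}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}
\title[Lozenges and the dynamical sine-Gordon field]{Three-periodic weighted lozenges and the dynamical sine-Gordon field at the free fermion point}
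\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat-bath dynamics of lozenge tilings of a torus with three-periodic weights, in the window where a smooth phase opens out of the rough phase. The mesh is $\eps$ and the weights are $1$ and $e^{-m\eps}$. For every real $m$ we prove that the stationary height process converges, on the diffusive time scale, to the dynamical massless sine-Gordon field with $\beta=4\pi$. This derives a singular stochastic PDE from a hard-core interface dynamics in two space dimensions. The proof combines a pointwise local limit theorem for the transfer matrix with a multiscale analysis of the Dirichlet form.
\end{abstract}
\maketitle

\section{Introduction}

A periodically weighted dimer model passes from its rough phase to a smooth phase through a window in which the correlation length is macroscopic. In this window the height field is not Gaussian \cite{Ch}. For two-periodic dominos, Mason \cite{M} showed that its two-point function is that of the massless sine-Gordon field with $\beta=4\pi$ constructed in \cite{BW}. Berestycki, Mason and Rey \cite{BMR} have since obtained all moments in Temperleyan domains. These results describe a single sample of the surface.

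The sine-Gordon field is also the equilibrium of the stochastic PDE
\begin{equation}\label{spde}
\partial_t\ph=\Delta\ph-2z\sqrt{4\pi}\,{:}\sin(\sqrt{4\pi}\ph){:}+\sqrt2\,\xi,
\end{equation}
where $\xi$ is space-time white noise. Equations of this form have long served as models for the motion of a crystal surface near roughening. Their solution theory is due to Hairer and Shen \cite{HS}, see also \cite{CHS}. For tiling dynamics there are results on mixing times \cite{LRS,W,AT} and hydrodynamic limits \cite{LT1,LT2} with uniform weights, and a continuous analogue is studied in \cite{CGT}. Other singular equations have been derived from lattice dynamics, notably KPZ from weakly asymmetric exclusion \cite{BG} and $\Phi^4_2$ from the long-range Ising--Kac model \cite{MW}. We know of no earlier derivation of \eqref{spde} from a discrete surface. Our main result is such a derivation.

\begin{theorem}\label{main}
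Fix $m\in\R$. Let $(h_t)_{t\ge0}$ be the height function of the stationary heat-bath dynamics \eqref{gen} on lozenge tilings of the torus with mesh $\eps$ and three-periodic weights $1$ and $e^{-m\eps}$. As $\eps\to0$, the finite-dimensional distributions of $(\sqrt\pi\,h_t)_{t\ge0}$ converge to those of the stationary dynamical sine-Gordon field with
\[
\beta=4\pi,\qquad z=\frac{m}{3\sqrt3\,\pi}.
\]
\end{theorem}

The tiling model and the state space are defined in section \ref{sdimer}. The limit is defined in Theorem \ref{exist}, both through its Dirichlet form and as the limit of mollified versions of \eqref{spde}.

The value $\beta=4\pi$ is the first at which the drift in \eqref{spde} fails to exist at a fixed time \cite{HS}. It is also where the sine-Gordon measure becomes singular with respect to the free field \cite{GM}. On the lattice, the logarithm of the density with respect to uniform tilings has variance of order $\log(1/\eps)$. So the theorem cannot be deduced from the case $m=0$ by a change of measure. One has to show that the logarithmically many scales which contribute to the drift do not slow the surface down.

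We do this in three steps. First, the equilibrium measure is within a power of $\eps$ of a mollified sine-Gordon measure. Second, every bounded observable of bounded Dirichlet energy is within a power of $\eps$ of a smooth function of the field. These powers absorb the logarithms, and allow us, third, to move the observable to the continuum and coarse-grain it with almost no gain of energy.

Section \ref{sdimer} introduces the model and states the asymptotics of its transfer matrix, Theorem \ref{llt}. Section \ref{ssg} constructs the limit and proves the continuum estimates. Section \ref{sheight} carries out the three steps and ends with the proof of Theorem \ref{main}. Theorem \ref{llt} is proved in section \ref{sasym}, and the Appendix contains moment bounds.

\begin{remark}
We use the honeycomb analogue of the weighting in \cite{M} because it has the exact eigenfunction found by Wilson \cite{W}. We also use the summation by parts behind the gradient condition of \cite{LRS,LT1}. The continuum estimates follow the Polchinski equation method of \cite{BK,BB}, with an approximate potential in the spirit of \cite{GM}.
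\end{remark}

\begin{remark}
We do not treat dominos, single-flip dynamics, the whole plane or non-stationary initial data. Our mollified equation \eqref{mspde} is reversible, whereas \cite{HS} mollify the noise. We do not use regularity structures, and we do not compare the two regularisations pathwise.
\end{remark}

\section{The dimer model}\label{sdimer}

Let $N$ be an even integer and set
\[
L=3N,\quad n=2N,\quad \eps=2\pi/L,\quad \tau=\sqrt3\,\eps/2,\quad \T=(\R/2\pi\Z)\times(\R/\sqrt3\pi\Z).
\]
Row $y\in\Z/L\Z$ consists of the sites $x\in(\Z+y/2)/L\Z$, and $(x,y)$ is drawn at $(\eps x,\tau y)\in\T$. Distances between rows are measured in $\T$. A tiling is encoded by the centres of the lozenges of one type, called \emph{beads}. The beads of consecutive rows interlace, and we take $N$ of them in each row. The other $n$ sites of a row are \emph{holes}. They lift to paths $X_i(y)$, $i\in\Z$, with steps $\pm\frac12$ and with $X_i<X_{i+1}$, $X_{i+n}=X_i+L$. The integer $\mathrm{wind}$ is defined by $X_i(y+L)=X_{i+\mathrm{wind}}(y)$. Let $\tm$ be the uniform measure on all these tilings.

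A site is \emph{marked} if $x\in\frac32\Z$. The measure $\mu$ is supported on $\{\mathrm{wind}=0\}$ and gives weight $e^{-m\eps}$ to each bead on a marked site. Put
\[
\theta(y)=\eps\sum_{i=1}^nX_i(y),\qquad p_k(y)=\sum_{i=1}^ne^{ik\eps X_i(y)},\qquad S_B=\frac{2m\eps}3\sum_{y\in B}\re p_n(y)
\]
for a set $B$ of rows. Write $|B|=\tau\#B$, and $S$ for the sum over all rows. The indicator of a marked site is $(1+2\cos(n\eps x))/3$, so $d\mu\propto1_{\{\mathrm{wind}=0\}}e^Sd\tm$.

The height function is $h(\eps x,y')=i+\frac12-\frac23x$ for $X_i(y)<x<X_{i+1}(y)$ and $\tau y\le y'<\tau(y+1)$. It is defined up to an integer constant. We regard $\ph_\eps=\sqrt\pi\,h$ as an element of
\[
\cH=H^{-\sigma}(\T)/\sqrt\pi\,\Z,
\]
where $\sigma$ is a large absolute constant ($10^4$ suffices). On each row, modulo $2\pi$,
\begin{equation}\label{modes}
\sqrt{4\pi}\,\ph_\eps(x)=\pi-\theta+\sum_{k\ge1}\frac{\bar p_ke^{ikx}-p_ke^{-ikx}}{ik}.
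\end{equation}

Given all other beads, a bead $b$ at position $x_b$ can move in the interval $(l_b,r_b)$ bounded by the nearest beads of the two adjacent rows. This interval has $\ell_b=r_b-l_b$ sites. Let $\E_b,\Var_b,\Cov_b$ refer to resampling $b$ from its conditional law under $\mu$. The heat-bath dynamics has generator and Dirichlet form
\begin{equation}\label{gen}
\cL_\eps=\frac8{3\eps^2}\sum_b(\E_b-1),\qquad\cE_\eps(F)=\frac8{3\eps^2}\E_\mu\sum_b\Var_bF.
\end{equation}
Between two consecutive beads there is one bead of each adjacent row. Hence, for any function $G$ on the circle,
\begin{equation}\label{grad}
\sum_{b\text{ in row }y}\big(G(l_b)+G(r_b)\big)=\sum_{b\text{ in rows }y\pm1}G(x_b).
\end{equation}
The same observation for lifted positions gives the following fact. Under uniform resampling at rate one, the mean height $H(y)$ of row $y$ has drift
\begin{equation}\label{heat}
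\tfrac12\big(H(y-1)+H(y+1)\big)-H(y).
\end{equation}

An event is \emph{negligible} if its probability is $O(\eps^R)$ for every $R$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $\{|X|>\eps^{-s}Y\}$ is negligible for every $s>0$, uniformly in any indices. Both notions survive a change of measure whose density has $L^2$ norm at most $\eps^{-C}$. If $Y\ge\eps^C$ is deterministic and $\|X\|_2\le\eps^{-C}$, then $X\prec Y$ passes to conditional expectations of $X$. Constants may depend on $m$.

Let $\eta$ denote the set of holes in a row, and let $\varpi(\eta)\propto\prod_{i<j}|e^{i\eps X_i}-e^{i\eps X_j}|^2$. The ground state transform $P$ of the uniform transfer matrix is a Markov kernel which preserves the probability measure $\varpi$. Let $P_j(\eta,\eta')$ be its $j$-step density with respect to $\varpi$. Under $\tm$, rows $\eta_1,\dots,\eta_J$ separated cyclically by $j_1,\dots,j_J$ steps have joint density $\prod_iP_{j_i}(\eta_i,\eta_{i+1})/\Tr P^L$. Given these rows, the strips between them are independent.

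We now describe the Gaussian counterpart of $P$. Fix $0<\kappa\le\kappa_0:=10^{-3}$ and put
\[
D=\lfloor\eps^{-\kappa}\rfloor,\qquad w=D^{-1/10},\qquad Z=(\theta\bmod2\pi,\ p_1,\dots,p_D).
\]
Let $\gamma$ be the law under which these coordinates are independent, $\theta$ is uniform, and $p_k$ is complex Gaussian with $\E|p_k|^2=k$. Let $\theta$ evolve as a Brownian motion with variance $2v$ at time $v$, and $p_k$ as an Ornstein--Uhlenbeck process of rate $k$. Denote the transition density with respect to $\gamma$ by $G_v(Z,Z')$. Through \eqref{modes}, this process describes the first $D$ modes of the free field on a cylinder. Let $\Phi_D$ be the right side of \eqref{modes} truncated at $k=D$, and define the vertex operator
\[
\cV(Z)=e^{\sum_{k\le D}1/k}\int_0^{2\pi}e^{i\Phi_D(x)}\frac{dx}{2\pi}.
\]
Let $\cV_{v,v'}(Z,Z')$ be its expectation at time $v$ along the bridge from $Z$ to $Z'$ of length $v+v'$.

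Call $Z$ \emph{moderate} if $|p_k|^2\le2k/w$ for all $k\le D$. For moderate $Z,Z'$ and $w/2\le v,v'\le\sqrt3\pi$, the explicit Gaussian formulas give
\begin{equation}\label{mehler}
|\log G_v|\le Cw^{-3},\qquad|\cV_{v,v'}|\le C/w,\qquad\mathrm{Lip}(\log G_v)+\mathrm{Lip}(\cV_{v,v'})\le D.
\end{equation}
Here Lipschitz constants refer to the maximum norm in all the arguments. The next theorem says that these formulas hold pointwise on the lattice.

\begin{theorem}\label{llt}
There is a set of \emph{good} rows, obtained from $\{|p_k|^2\le k/w\text{ for all }k\le D\}$ by removing a set of $\varpi$-measure at most $\exp(-cw^{-9})$, with the following properties. Let $\eta,\eta'$ be good, with modes $Z,Z'$, and let $v=\tau j$ and $v'=\tau j'$ lie in $[w,\sqrt3\pi]$.
\begin{enumerate}
\item[(a)] $P_j(\eta,\eta')=G_v(Z,Z')(1+O(\sqrt\eps))$.
\item[(b)] If $j+j'\le L$, the chain $P$ satisfies $\E[\bar p_n(\eta_j)\mid\eta_0=\eta,\eta_{j+j'}=\eta']=\cV_{v,v'}(Z,Z')+O(\sqrt\eps)$.
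\item[(c)] The modes of a $\varpi$-distributed row can be coupled with a sample of $\gamma$ so that all coordinates differ by at most $\eps^{1/10}$, except with probability $\exp(-\eps^{-1/50})$.
\item[(d)] We have $1\le\Tr P^L\le C$. A one-row event negligible for $\varpi$ is negligible for $\tm$. In particular, the event that some row is not good is negligible.
\end{enumerate}
\end{theorem}

The proof is in section \ref{sasym}. Write $D_0,w_0$ for the values of $D,w$ at $\kappa=\kappa_0$.

\begin{lemma}\label{rows}
Under $\tm$, for $k\le D_0$ and $\tau|y-y'|\le1$,
\[
|\theta(y)-\theta(y')|+k^{-1}|p_k(y)-p_k(y')|\prec(\tau|y-y'|+w_0)^{1/2}.
\]
Consider a family of rows with spacings at most $\eps^s$, where $s>0$. Outside a negligible event, their hole sets determine their relative heights and $\mathrm{wind}$. Moreover $\tm(\mathrm{wind}=0)\ge c$.
\end{lemma}

\begin{proof}
Take rows with spacings at least $w_0$, and compare their modes with the periodic Gaussian process. By Theorem \ref{llt} and \eqref{mehler}, outside negligible events the two laws agree up to a bounded factor once each coordinate is moved by at most $\eps^{1/10}$. Indeed the density is at most $\exp(Cw_0^{-4})$, which is beaten by the probabilities $\exp(-cw_0^{-9})$ and $\exp(-\eps^{-1/50})$. Gaussian tails now give the bound, with $\theta$ read modulo $2\pi$. For rows closer than $w_0$, compare both with a third row.

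One step changes $\theta$ by at most $2\pi/3$. So over a distance $\eps^s$, on which all increments are small modulo $2\pi$, they are small as real numbers. As $s$ is arbitrary, the bound holds as stated. The second claim follows since $\theta(L)-\theta(0)=2\pi\,\mathrm{wind}$. The last holds because a Brownian loop on the circle has winding zero with positive probability.
\end{proof}

The following estimates are proved in the Appendix. Put $\ell_*=(\log1/\eps)^{2/3}$.

\begin{lemma}\label{mom}
Under $\tm$ the following hold.
\begin{enumerate}
\item[(a)] $\E e^{pS_B}\le\eps^{-C_p}$ for each real $p$, and $S_B\prec|B|^{1/2}$.
\item[(b)] Let $u=\eps^s$ with $0<s<1$. Cut $\T$ into horizontal strips of width comparable to $u$, and let $B_j$ lie in the $j$th strip. Then $\sum_jS_{B_j}^2=c_\eps+O_\prec(u^{1/6})$ for a deterministic $c_\eps=O(\log1/\eps)$.
\item[(c)] Outside a negligible event, $\ell_b\le\ell_*$ for all $b$. Let $1_{\ell}(x,y)$ indicate that $(x,y)$ is the first site of the interval of a bead with $\ell_b=\ell$. There are constants $0\le q_\ell\le Ce^{-c\ell^2}$, independent of $\eps$, such that for deterministic $f$ and $\ell\le\ell_*$,
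\[
\sum_{x,y}f(x,y)\big(1_\ell(x,y)-q_\ell\big)\prec\eps^{-1}\|f\|_\infty.
\]
\end{enumerate}
\end{lemma}

By translation invariance, $S_B$ has mean zero given $\mathrm{wind}=0$. Jensen's inequality and (a) then show that $d\mu/d\tm$ has $L^2$ norm at most $\eps^{-C}$. Thus all the $\prec$ bounds hold under $\mu$, and also under the measures defined with $S_B$ in place of $S$.

\section{The sine-Gordon field}\label{ssg}

The free field on $\cH$ has covariance $(-\Delta)^{-1}$ on the nonzero modes, and an independent spatial mean which is uniform modulo $\sqrt\pi$. Let $\varrho$ be a smooth, radial, compactly supported probability density on $\R^2$. Put $\varrho_\delta=\delta^{-2}\varrho(\cdot/\delta)$ and $C_\varrho=\exp(-\iint\log|x-x'|\varrho(x)\varrho(x')\,dx\,dx')$. With this constant, the two-point function of $C_\varrho\delta^{-1}e^{\pm i\sqrt{4\pi}\varrho_\delta*\ph}$ has the singularity $|x-x'|^{-2}$ in the limit $\delta\to0$. Let
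\[
V(\ph)=-2C_\varrho\delta^{-1}\int_\T z\cos(\sqrt{4\pi}\,\varrho_\delta*\ph),
\]
and let $\nu_\delta$ be the free field reweighted by $e^{-V}$.

Let $\cC$ be the class of functions on $\cH$ which are bounded together with their derivatives of all orders. For $f\in\cC$, let $\nabla f\in H^\sigma$ be the $L^2(\T)$ gradient. We write $|\cdot|$ for the norm of $L^2(\T)$ and $\|\cdot\|$ for its operator norm. The equation
\begin{equation}\label{mspde}
\partial_t\ph=\Delta\ph-\nabla V(\ph)+\sqrt2\,\xi
\end{equation}
is a smooth bounded perturbation of the stochastic heat equation. It is reversible for $\nu_\delta$, and its Dirichlet form is the closure of $\E_{\nu_\delta}|\nabla f|^2$ on $\cC$.

\begin{theorem}\label{exist}
Let $z\in\R$. As $\delta\to0$, $\nu_\delta$ converges weakly to a measure $\nu$ independent of $\varrho$. The form $\cE(f)=\E_\nu|\nabla f|^2$ on $\cC$ is closable in $L^2(\nu)$. The finite-dimensional distributions of the stationary solution of \eqref{mspde} converge to those of the $\nu$-stationary Markov process associated with the closure.
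\end{theorem}

We call this process the \emph{dynamical sine-Gordon field}. Existence of finite-volume sine-Gordon measures is well known, see \cite{BW,GM}, but we need estimates in a particular form and give the proof.

Decompose the free field as $\ph=\psi_r+\int_0^re^{s\Delta/2}dB_s$, where $B$ is a cylindrical Brownian motion and the two terms are independent. Thus $\psi_0=\ph$, and $\psi_r$ has covariance $\int_r^\infty e^{s\Delta}ds$ on the nonzero modes. Let $V_r(\psi)=-\log\E[e^{-V(\ph)}\mid\psi_r=\psi]$.

From now on we reweight the whole path $(\psi_r)$ by $e^{-V(\ph)}$. As $r$ decreases, $\psi_r$ is then a diffusion with covariance $e^{r\Delta}$ and drift $-e^{r\Delta}\nabla V_r$; this is the Polchinski flow of \cite{BB}. It\^o's formula gives, for smooth $X$ and $r'\le r$,
\begin{equation}\label{ito}
X_r(\psi_r)=\E\Big[X_{r'}(\psi_{r'})+\int_{r'}^r(\sD X)_s(\psi_s)\,ds\ \Big|\ \psi_r\Big],
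\end{equation}
where $\sD=\partial_r-\frac12\Tr(e^{r\Delta}\nabla^2)+\langle\nabla V_r,e^{r\Delta}\nabla\,\cdot\,\rangle$.

\begin{proposition}\label{pol}
Allow $z$ to be a bounded function on $\T$. There are $r_0,C>0$ such that, for $r\le r_0$ and small $\delta$, uniformly in the field,
\begin{gather}
\|e^{r\Delta}\nabla V_r\|_\infty+\|e^{r\Delta/2}\nabla^2V_r\,e^{r\Delta/2}\|\le Cr^{-1/2},\qquad|\nabla^2V_r\,g|\le Cr^{-1/2}\|g\|_{C^1},\label{hess}\\
\big\|\Cov(e^{r\Delta/2}\nabla V(\ph)\mid\psi_r)\big\|\le C(r^{-1/2}+\log1/\delta).\label{covb}
\end{gather}
The free field expectation of $e^{-V}$ is at most $\delta^{-C}$. For constant $z$, $\nu_\delta$ converges weakly to a limit independent of $\varrho$.
\end{proposition}

\begin{proof}
Write $V_r(\psi)=U_r(\chi)$ with $\chi=\sqrt{4\pi}\varrho_\delta*\psi$. In this proof derivatives are taken in $\chi$, so $e^{r\Delta}$ is replaced in $\sD$ by convolution with $Q_r=4\pi e^{r\Delta}(\varrho_\delta*\varrho_\delta)$. Put
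\[
d_r=\sqrt r+\delta,\qquad c_r=\int_0^rQ_s\,ds,\qquad W_r=C_\varrho\delta^{-1}e^{-c_r(0)/2},\qquad k^\pm_r=W_r^2(e^{\pm c_r}-1).
\]
For $r\le1$, heat kernel bounds give $W_r\asymp1/d_r$, $\|\partial^jQ_r\|_{L^1}\le Cd_r^{-j}$, and
\[
0\le k_r^+(x)\le\frac{Ce^{-c|x|/d_r}}{(|x|+\delta)^2},\qquad\int|x|k^+_r\le Cd_r,\qquad\int|k_r^-|\le W_r^2\int c_r\le C.
\]
The terms of first and second order in $z$ of $U_r$ are $U^1=-2W_r\int z\cos\chi$ and
\[
U^2=-\iint z(x)z(x')\big[k_r^+(x-x')\cos(\chi(x)-\chi(x'))+k^-_r(x-x')\cos(\chi(x)+\chi(x'))\big].
\]
Set $\bar U=U^1+U^2$, $R=U-\bar U$ and $H=\langle\nabla U^1,Q\nabla U^2\rangle+\frac12\langle\nabla U^2,Q\nabla U^2\rangle$. Then $R_0=0$, and the Polchinski equation $\partial_rU=\frac12\Tr(Q\nabla^2U)-\frac12\langle\nabla U,Q\nabla U\rangle$ gives
\begin{align*}
\sD R&=\tfrac12\langle\nabla R,Q\nabla R\rangle-H,\\
\sD\nabla R&=-\nabla^2\bar U\,Q\nabla R-\nabla H,\\
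\sD\nabla^2R&=-\nabla^3\bar U(Q\nabla R,\cdot,\cdot)-\nabla^2\bar U\,Q\nabla^2R-\nabla^2R\,Q\nabla^2\bar U-\nabla^2R\,Q\nabla^2R-\nabla^2H.
\end{align*}
Differentiating the $k^+$ term in a direction $g$ produces the factor $g(x)-g(x')$. If $g$ has been smoothed by $Q_r$, this gains $|x-x'|/d_r$, which makes the integral of $k^+_r$ bounded. In particular, $H$ is an integral of exponentials in three or four values of $\chi$, with a kernel whose integral over all points but one is $O(1/d_r)$. Consequently, for $p=2,\infty$ and $\|g\|_\infty\le1$, each of
\[
\|Q\nabla\bar U\|_\infty,\quad\|\nabla^2\bar U\,Q\|_{L^p\to L^p},\quad\|\nabla^3\bar U(Qg,\cdot,\cdot)\|,\quad|H|,\quad\|\nabla H\|_\infty,\quad\|\nabla^2H\|
\]
is at most $C/d_r$. Now apply \eqref{ito} and take suprema over the field; these are finite for fixed $\delta$. Since $\int_0^rds/d_s\le2\sqrt r$, Gronwall's lemma gives $\|\nabla R_r\|_\infty\le C\sqrt r$, and then $|R_r|\le C\sqrt r$. The quantity $a(r)=\sup\|\nabla^2R_r\|$ satisfies $a(r)\le C\int_0^r((1+a)/d_s+a^2)\,ds$. So $a(r)\le C\sqrt r$ for $r\le r_0$. Together with the explicit form of $\bar U$, this proves \eqref{hess}.

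For $X_r=W_re^{i\chi(x)}$ we have $\sD X=iX\,(Q\nabla U)(x)=O(d_r^{-2})$. By \eqref{ito}, $|\E[X_0\mid\psi_r]|\le C(r^{-1/2}+\log1/\delta)$. Hence the same bound holds for $\|\E[\nabla^2V\mid\psi_r]\|$. Now \eqref{covb} follows from \eqref{hess} and the identity $\nabla^2V_r=\E[\nabla^2V\mid\psi_r]-\Cov(\nabla V\mid\psi_r)$. The bound on the expectation of $e^{-V}$ follows from $|U_{r_0}|\le C\log1/\delta$.

Finally let $z$ be constant and fix $r$. Up to a factor $e^{O(\sqrt r)}$, the law of $\psi_r$ has density proportional to $e^{-\bar U_r}$ with respect to its free law. Change $\bar U_r$ by a constant, replacing $\cos$ by $\cos-1$ in the $k^+$ term. Then $\bar U_r$ is bounded below uniformly in $\delta$, and it converges on smooth fields to a limit independent of $\varrho$. So the normalised densities $e^{-\bar U_r}$ converge in $L^1$. By the drift bound in \eqref{hess}, $\ph-\psi_r\to0$ in probability as $r\to0$, uniformly in $\delta$. Therefore $\nu_\delta$ converges.
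\end{proof}

For $f\in\cC$ define
\[
f_r(\psi)=\E[f(\ph)\mid\psi_r=\psi],\qquad g_r=e^{r\Delta/2}\nabla f_r,\qquad\mathcal S_rf(\ph)=\E[f_r(\psi_r)\mid\ph],
\]
and put $I_f(r)=\E|g_r(\psi_r)|^2$ and $T_f(r)=\E\Var(f\mid\psi_r)$. Note that $I_f(0)=\E_{\nu_\delta}|\nabla f|^2$.

\begin{lemma}\label{smooth}
Let $0\le r'\le r\le r_0$. Uniformly in $\delta$, the following hold.
\begin{enumerate}
\item[(a)] $T_f(r)=\int_0^rI_f$, \ $I_f(r)\le e^{C\sqrt r}I_f(r')$, \ and $r|g_r|^2\le C\Var(f\mid\psi_r)$.
\item[(b)] $\E|\nabla\mathcal S_rf|^2\le I_f(r)$ and $\E(\mathcal S_rf-f)^2\le T_f(r)$.
\item[(c)] If $\Xi$ is bounded and measurable with values in a Hilbert space, then $\ph\mapsto\E[\Xi(\psi_r)\mid\ph]$ has bounded derivatives of all orders on $\cH$. Its $C^2$ norm is at most $Cr^{-C}\sup|\Xi|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sD f_r=0$, hence $\sD f_r^2=-|g_r|^2$ and
\begin{equation}\label{dgrad}
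\sD\nabla f_r=-\nabla^2V_r\,e^{r\Delta}\nabla f_r.
\end{equation}
The first identity gives $\Var(f\mid\psi_r)=\int_0^r\E[|g_s|^2\mid\psi_r]\,ds$. The second, with \eqref{hess} and $\Delta\le0$, gives $\sD|g_r|^2\le Cr^{-1/2}|g_r|^2$. So $|g_r|^2\le e^{C\sqrt r}\E[|g_{r'}|^2\mid\psi_r]$, and (a) follows.

The law of $\psi_r$ given $\ph$ is not affected by the reweighting. It is Gaussian with mean $e^{r\Delta}\ph$ and covariance $e^{r\Delta}\int_0^re^{s\Delta}ds$. Thus $\nabla\mathcal S_rf=e^{r\Delta/2}\E[g_r\mid\ph]$, and (b) is Jensen's inequality. The Cameron--Martin norm of $e^{r\Delta}g$ for this law is at most $Cr^{-C}\|g\|_{H^{-\sigma}}$, which gives (c).
\end{proof}

The next lemma is a form of Mosco convergence on varying spaces, compare \cite{KS}.

\begin{lemma}\label{crit}
The form $\cE$ is closable. Consider a sequence of stationary reversible Markov processes with Dirichlet forms $\cE_k$, and $\cH$-valued observables $\ph_k$ whose laws converge to $\nu$. Suppose that:
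\begin{enumerate}
\item[(I)] $\cE_k(f(\ph_k))\to\cE(f)$ for $f\in\cC$;
\item[(II)] if $|F_k|\le1$ and $\cE_k(F_k)\to A^2\le1$ along a subsequence, then for each small $r>0$ there are $f_k\in\cC$, bounded in $C^2$, such that along this subsequence
\[
\limsup\|F_k-f_k(\ph_k)\|_2^2\le Cr,\qquad\limsup\cE(f_k)\le e^{C\sqrt r}A^2.
\]
\end{enumerate}
Then the finite-dimensional distributions of $\ph_k$ converge to those of the dynamical sine-Gordon field.
\end{lemma}

\begin{proof}
Let $f^{j}\to f$ in $L^2(\nu)$, with all functions in $\cC$. Since $I_f(r)^{1/2}$ is a seminorm in $f$, Lemma \ref{smooth}(a) gives
\[
I_f(r)^{1/2}\le e^{C\sqrt r}(\E_{\nu_\delta}|\nabla f^{j}|^2)^{1/2}+Cr^{-1/2}\|f-f^{j}\|_{L^2(\nu_\delta)}.
\]
For a fixed Fourier mode $e$, \eqref{dgrad} and \eqref{hess} show that $\sD\langle e,\nabla f_r\rangle$ has $L^2$ norm $O(r^{-1/2})$. Also $T_{\langle e,\nabla f\rangle}(r)=O(r)$. So $\langle e,g_r(\psi_r)\rangle-\langle e,\nabla f(\ph)\rangle\to0$ in $L^2$ as $r\to0$, uniformly in $\delta$. Let $\delta\to0$, then $j\to\infty$, then $r\to0$. We obtain $\cE(f)\le\liminf\cE(f^{j})$, which is equivalent to closability.

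For uniformly bounded functions, say that $F_k\to F$ if $\|F-f\|_{L^2(\nu)}+\limsup\|F_k-f(\ph_k)\|_2$ can be made arbitrarily small with $f\in\cC$. This convergence is preserved by products and implies convergence of expectations. It therefore suffices to show that the semigroups preserve it. They are norm limits, uniformly in $k$, of polynomials in the resolvents $\mathcal R_k=(1-\cL_k)^{-1}$, which are contractions. So it suffices to show that $F_k:=\mathcal R_k[g(\ph_k)]\to\mathcal Rg$ for $g\in\cC$ with $|g|\le1$.

The function $F_k$ minimises $J_k(F)=\cE_k(F)+\|F-g(\ph_k)\|_2^2$, and satisfies $|F_k|\le1$ and $\cE_k(F_k)\le1$. Let $J$ be the analogous functional for $\cE$, with minimum $J_*=\inf_\cC J$. Weak convergence is uniform on $C^2$-bounded sets of functions, so (II) gives $\liminf J_k(F_k)\ge J_*$. For $f\in\cC$, (I) then gives
\[
\limsup\|f(\ph_k)-F_k\|_2^2\le\limsup\big(J_k(f(\ph_k))-J_k(F_k)\big)\le J(f)-J_*.
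\]
Likewise $\|f-\mathcal Rg\|_2^2\le J(f)-J_*$. The right side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
It remains to check (I) and (II) for \eqref{mspde}. Condition (I) follows from $\nu_\delta\to\nu$. For (II), approximate $F_k$ in the form norm by $f\in\cC$ with $|f|\le2$. Take $f_k=\mathcal S_rf$ and apply Lemma \ref{smooth}.
\end{proof}

For a union $B$ of horizontal strips of total width $|B|$, define the continuum $S_B$ as $-V$ with $\delta=\eps$ and with the integral restricted to $B$. The following is proved in the Appendix.

\begin{lemma}\label{cmom}
Parts (a) and (b) of Lemma \ref{mom} hold for the continuum $S_B$ under the free field.
\end{lemma}

\section{The height field}\label{sheight}

From now on $z=m/(3\sqrt3\pi)$, so that $2m\eps/3=4\pi z\tau$. Let $\|\cdot\|_{BL}$ be the sum of the supremum norm and the Lipschitz constant on $\cH$. We begin with the equilibrium measure.

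\begin{proposition}\label{static}
There is $c_0\in(0,\frac12)$ such that $|\E_\mu f(\ph_\eps)-\E_{\nu_\eps}f|\le C\eps^{c_0}\|f\|_{BL}$.
\end{proposition}

\begin{proof}
Take $\kappa=\kappa_0$ and $u=\sqrt w$. Choose $J\asymp1/u$ rows with spacings comparable to $u$, and call them lines. Let $B_j$ be the part of the $j$th strip at distance at least $w$ from the lines, and put $S_j=S_{B_j}$. We treat the lattice and the continuum together, with reference measures $\tm$ and the free field.

By Lemmas \ref{mom} and \ref{cmom}, $S-\sum S_j\prec\sqrt u$. Replacing $S$ by $\sum S_j$ therefore changes $\mu$ and $\nu_\eps$ by $O(u^{1/3})$ in total variation. By Lemma \ref{rows}, we may read the condition $\mathrm{wind}=0$ from the lines. Under the reference measures the $S_j$ are independent given the lines, and $S_j\prec\sqrt u$. Put $\bar S_j=\E[S_j\mid\text{lines}]$. Expanding each factor to second order and using part (b) of the two lemmas, we get
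\begin{equation}\label{cond}
\E\big[e^{\sum S_j}\mid\text{lines}\big]=\exp\Big(\tfrac12c_\eps+\sum_j\big(\bar S_j-\tfrac12\bar S_j^2\big)+O_\prec(u^{1/6})\Big).
\end{equation}

Let $Z_j$ be the modes on the $j$th line. Put $s_j=4\pi z\int\re\cV_{v,v'}(Z_j,Z_{j+1})\,dv$, where $v,v'$ are the distances to the two lines and the integral runs across $B_j$. On the lattice, Theorem \ref{llt}(b) gives $\bar S_j=s_j+O(\sqrt\eps)$ when the lines are good.

In the continuum, the radial mollifier does not change harmonic functions. So $\bar S_j$ is given by the same formula, with $D=\infty$ and with $\theta$ real. The normalisations of the two vertex operators agree, since $\exp(2\sum_k\cos(kx)/k)=|2\sin(x/2)|^{-2}$. Modes above $D$ enter with a factor $e^{-wD}$.

Let $\mathcal G$ be the set where $|p_k|^2\le k/w$ on every line, and the increments of $\theta$ between consecutive lines have representatives in $[-1,1]$ which sum to zero. On $\mathcal G$, the other windings of the $\theta$ bridges have relative weight $O(e^{-c/u})$. Thus in the continuum $\bar S_j=s_j+O_\prec(\eps)$, and $\E[S_j\mid Z_1,\dots,Z_J]=s_j+O(\eps)$ everywhere on $\mathcal G$. Define
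\[
\mathcal D=1_{\mathcal G}\prod_jG_{v_j}(Z_j,Z_{j+1})\,e^{s_j-s_j^2/2},
\]
where $v_j$ are the spacings.

By \eqref{cond} and Theorem \ref{llt}(a), the law of the lines under $\mu$ is within $O(u^{1/7})$ in total variation of the normalised measure $\mathcal D\,d\varpi^J$ on good lines. Similarly, the law of $(Z_j)$ under $\nu_\eps$ is within $O(u^{1/7})$ of the normalised measure $\mathcal D\,d\gamma^J$. Here the exceptional event in \eqref{cond} also has negligible $\mathcal D$-mass. Indeed, on the sets in question $e^{\sum s_j}$ has $L^2$ norm at most $\eps^{-C}$ for the reference measure, by conditional Jensen. The total $\mathcal D$-mass is at least $\eps^C$, since $c_\eps=O(\log1/\eps)$.

Now couple $\varpi^J$ and $\gamma^J$ by Theorem \ref{llt}(c). By \eqref{mehler}, $\mathcal D\le\exp(Cw^{-4})$, so the failure of the coupling and the set removed from the good rows carry negligible mass. So does the $\eps^{1/10}$-neighbourhood of the boundary of $\mathcal G$, by Gaussian tails. Elsewhere the coupling changes $\mathcal D$ by a factor $1+O(D^2\eps^{1/10})$. Hence $\mu$ and $\nu_\eps$ can be coupled so that all the $Z_j$ agree to within $\eps^{1/10}$, except with probability $O(u^{1/7})$.

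Finally, each field is within $O_\prec(\sqrt u)$ in $\cH$ of the piecewise constant interpolation of its first $D$ modes on the lines. For the free field this is a Gaussian estimate. On the lattice it follows from Lemma \ref{rows}, since the modes above $D$ contribute at most $CLD^{1-\sigma}\le\eps$. Both bounds survive the reweighting.
\end{proof}

We turn to the dynamics. The first step is a Poincar\'e inequality in thin strips.

\begin{lemma}\label{poin}
Let $u=\eps^s$ with $0<s<1$, and let $\mathcal A$ be a family of rows with spacings at most $Cu$. If $|F|\le1$, then
\[
\E_\mu\Var_\mu(F\mid\text{heights on }\mathcal A)\le Cu^2\cE_\eps(F)+O(\eps).
\]
\end{lemma}

\begin{proof}
First consider uniform weights and unit rates in a strip of $R$ steps with fixed boundary heights. We use Wilson's argument \cite{W}. The quantile coupling of the resamplings preserves the order of height functions, and there are a highest and a lowest configuration. By \eqref{heat}, the difference between their values of $\sum_y\sin(\pi y/R)H(y)$ decays in mean at rate $1-\cos(\pi/R)$. So all configurations coalesce at least at this exponential rate, and the spectral gap is at least $c/R^2$.

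Let $\mu^j$ be the measure with the weights removed in the $j$th strip. By Lemma \ref{mom}(a), $\frac19\le d\mu/d\mu^j\le9$ outside an event negligible for both measures. The one-bead conditional laws are always comparable. Hence the mean variance of $F$ under $\mu$, given the exterior of the strip, is at most
\[
C(u/\eps)^2\,\E_\mu\sum_{b\text{ in strip }j}\Var_bF+O(\eps^2).
\]
The strips are conditionally independent, so the Efron--Stein inequality finishes the proof.
\end{proof}

The next proposition shows that the field is the only slow variable.

\begin{proposition}\label{rellich}
Let $\kappa_1>0$ be small and put $K=\eps^{-\kappa_1}$. If $|F|\le1$ and $\cE_\eps(F)\le2$, then for small $\eps$ there is $f\in\cC$ with
\[
|f|\le1,\qquad\|f\|_{C^2}\le K^C,\qquad\|F-f(\ph_\eps)\|_{L^2(\mu)}\le C/K.
\]
The exponent $C$ does not depend on $\kappa_1$.
\end{proposition}

\begin{proof}
Put $u=1/K$, and use Theorem \ref{llt} with $\kappa=90\kappa_1$, so that $w\asymp u^9$. Let $\mathcal A$ be a family of rows with spacings comparable to $u$, and let $\mathcal B$ consist of the rows midway between them. Let $\eta_{\mathcal A},\eta_{\mathcal B}$ be their hole sets, and put $F'=\E_\mu[F\mid\eta_{\mathcal A}]$. Lemma \ref{poin} for both families, with Lemma \ref{rows}, gives
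\[
\|F-\E_\mu[F'\mid\eta_{\mathcal B}]\|_2\le Cu.
\]

Let $j=\lceil w/\tau\rceil$. Define $\mu'$ by removing the weights within $j$ steps of $\mathcal B$, and by reading the condition $\mathrm{wind}=0$ from $\eta_{\mathcal A}$. The removed rows have total width $O(u^8)$, so $\mu'$ is within $O(u^3)$ of $\mu$ in total variation. Let $F^\sharp(\eta_{\mathcal B})$ be the $\mu'$-expectation of $F'$, given $\eta_{\mathcal B}$ and given that all the rows $y\pm j$, $y\in\mathcal B$, are good. Then $\|F-F^\sharp\|_{L^2(\mu)}\le Cu$.

The conditional law which defines $F^\sharp$ depends on $\eta_{\mathcal B}$ only through the factor
\[
\prod_{y\in\mathcal B}P_j(\eta_{y-j},\eta_y)\,P_j(\eta_y,\eta_{y+j}).
\]
By Theorem \ref{llt}(a) and \eqref{mehler}, any two good configurations on $\mathcal B$ therefore satisfy
\[
|F^\sharp(\eta_{\mathcal B})-F^\sharp(\eta'_{\mathcal B})|\le D^2\|Z_{\mathcal B}-Z'_{\mathcal B}\|_\infty+D\sqrt\eps.
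\]
Let $f^\sharp(Z)$ be the infimum of $F^\sharp(\eta'_{\mathcal B})+D^2\|Z-Z'_{\mathcal B}\|_\infty$ over good $\eta'_{\mathcal B}$, truncated to $[-1,1]$. It is $D^2$-Lipschitz, and it is within $D\sqrt\eps$ of $F^\sharp$ on good configurations.

Mollify $f^\sharp$ at scale $D^{-3}$. Replace each mode on a row of $\mathcal B$ by its vertical average against a smooth bump of width $D^{-10}$. For small $\kappa_1$ this width exceeds $w_0$, so by Lemma \ref{rows} each mode changes by $O_\prec(D^{-4})$. By \eqref{modes}, the averaged modes are pairings of $\ph_\eps$ with test functions of $H^\sigma$ norm at most $D^C$. This gives $f$.
\end{proof}

For $g\in H^\sigma$, define the drift and the quadratic variation
\[
\mathsf b(g)=\frac8{3\eps^2}\sum_b\langle\E_b\ph_\eps-\ph_\eps,g\rangle,\qquad\Gamma(g)=\frac8{3\eps^2}\sum_b\Var_b\langle\ph_\eps,g\rangle.
\]

\begin{lemma}\label{drift}
Under $\mu$, with suprema over the unit ball of $H^\sigma$,
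\[
\sup_g|\mathsf b(g)|\prec1,\qquad\sup_g\big|\Gamma(g)-|g|^2\big|\prec\eps.
\]
\end{lemma}

\begin{proof}
By Fourier expansion and polarisation, it suffices to prove the bounds for fixed $g$ with $\|g\|_{C^4}\le1$. Indeed a union bound handles frequencies up to $1/\eps$, and deterministic bounds handle the others. We may assume that all $\ell_b\le\ell_*$. For a function $f$ on $\T$, let $f(b)$ be its value at the first site of the interval of $b$. Moving a bead of row $y$ from $x$ to $x'$ changes $\langle\ph_\eps,g\rangle$ by $\sqrt\pi\tau\int_{\eps x}^{\eps x'}g_y$, where $g_y$ is the vertical average of $g$ over that row.

Consider first the drift for uniform resampling. If $g$ does not depend on $x$, then by \eqref{heat} the drift is the pairing of $\ph_\eps$ with the second difference quotient of $g_y$. It is $O_\prec(1)$ by Lemma \ref{rows}. So suppose that each $g_y$ has mean zero, and let $G_y$ be its primitive with mean zero. The average of $G_y(\eps x)$ over the interval of $b$ is
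\[
\tfrac12\big(G_y(\eps l_b)+G_y(\eps r_b)\big)-\tfrac1{24}\eps^2(2\ell_b^2+1)\,\partial_xg(b)+O(\eps^3\ell_b^3).
\]
Subtract $G_y(\eps x_b)$ and sum over all beads. By \eqref{grad}, the terms in $G$ combine to give $\frac12\sum_b(G_{y+1}+G_{y-1}-2G_y)(\eps x_b)$. The drift thus equals
\[
\eps\sum_b\big(f_1(b)+\ell_b^2f_2(b)\big)+O(\ell_*^3),
\]
where $f_1,f_2$ are bounded in $C^1$ and have mean zero on horizontal circles. This is $O_\prec(1)$ by Lemma \ref{mom}(c).

The weights add a constant multiple of $\eps\sum_bg(b)o_b$, with error $O(\ell_*^2)$. Here $o_b$ is the covariance, under uniform resampling, of $x_b$ with the indicator that $x_b$ is marked. It depends only on $\ell_b$ and on the position of the interval relative to the marks. Its sum over the three relative positions is zero. So this term is also $O_\prec(1)$ by Lemma \ref{mom}(c).

Next, $\Var_b\langle\ph_\eps,g\rangle=\pi\tau^2\eps^2g(b)^2(\ell_b^2-1)/12+O(\eps^5\ell_b^3)$. Lemma \ref{mom}(c) gives $\Gamma(g)=\sigma_0|g|^2+O_\prec(\eps)$, for a constant $\sigma_0$ independent of $m$ and $g$. To find it, take $m=0$, $g(x,y)=\cos(2y/\sqrt3)$ and $X=\langle\ph_\eps,g\rangle$. By \eqref{heat}, $-\cL_\eps X=(\frac43+o(1))X$. Reversibility gives, for $\phi\in C_c^\infty(\R)$,
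\[
\tfrac43\E[X\phi(X)]=\sigma_0|g|^2\,\E\phi'(X)+o(1).
\]
By Proposition \ref{static}, $X$ converges to a centred Gaussian of variance $\frac34|g|^2$. Hence $\sigma_0=1$.
\end{proof}

We can now bound continuum derivatives by the lattice energy.

\begin{proposition}\label{ward}
Let $X:\cH\to H^\sigma$ satisfy $\|X\|_{BL}\le M$. For any $F$, any $f\in\cC$ and any $s>0$,
\begin{multline*}
|\E_{\nu_\eps}\langle\nabla f,X\rangle|\le\cE_\eps(F)^{1/2}\Big((\E_{\nu_\eps}|X|^2)^{1/2}+CM\eps^{c_0/2}\Big)\\
+C_sM\eps^{-s}\|F-f(\ph_\eps)\|_{L^2(\mu)}+CM\eps^{c_0}\|f\|_{C^2}.
\end{multline*}
\end{proposition}

\begin{proof}
Put $X_b=\E_bX(\ph_\eps)$ and
\[
\Lambda(F)=\frac8{3\eps^2}\E_\mu\sum_b\Cov_b\big(F,\langle\ph_\eps,X_b\rangle\big).
\]
There are $O(\eps^{-2})$ beads, and moving $b$ changes $\ph_\eps$ by $O(\eps^2\ell_b)$ in $H^{-\sigma}$. In particular $\|X_b-X(\ph_\eps)\|_{H^\sigma}\prec M\eps^2$. We use Lemma \ref{drift} three times. First, by Cauchy--Schwarz,
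\[
|\Lambda(F)|^2\le\cE_\eps(F)\big(\E_\mu|X(\ph_\eps)|^2+CM^2\sqrt\eps\big).
\]
Second, $\Lambda(F)=\E_\mu[FY]$, where $Y=-\mathsf b(X(\ph_\eps))+O_\prec(M)$. As $Y/M$ is deterministically bounded by a power of $1/\eps$, we have $\|Y\|_2\le C_sM\eps^{-s}$. Third, Taylor's formula for $f$ and polarisation of $\Gamma$ give
\[
\Lambda(f(\ph_\eps))=\E_\mu\langle\nabla f,X\rangle(\ph_\eps)+O(M\sqrt\eps\,\|f\|_{C^2}).
\]
Combine these, and use Proposition \ref{static} to replace $\mu$ by $\nu_\eps$ in the expectations of $|X|^2$ and $\langle\nabla f,X\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We check the hypotheses of Lemma \ref{crit}. The law of $\ph_\eps$ converges to $\nu$ by Propositions \ref{static} and \ref{pol}. Condition (I) follows from Taylor's formula and Lemma \ref{drift}.

For (II), let $|F|\le1$ with $\cE_\eps(F)\to A^2\le1$. We use the decomposition of section \ref{ssg} with $\delta=\eps$. Choose positive exponents $\kappa_3\ll\kappa_2\ll\kappa_1\ll c_0$, each sufficiently small in terms of the next. Let $f$ and $f^\flat$ be the approximations of $F$ given by Proposition \ref{rellich} with exponents $\kappa_1$ and $\kappa_3$. Put
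\[
r_1=\eps^{\kappa_2},\qquad r_2=(\log1/\eps)^{-2},
\]
and write $I=I_f$, $T=T_f$. Proposition \ref{static} gives $\|f-f^\flat\|_{L^2(\nu_\eps)}\le C\eps^{\kappa_3}$. Lemma \ref{smooth}(a) applied to $f^\flat$ then gives, for small $\eps$,
\begin{equation}\label{start}
T(r_1)\le C\eps^{2\kappa_3}+Cr_1\eps^{-C\kappa_3}\le r_2.
\end{equation}

Let $r_1\le r\le r_2$. Differentiating the conditional expectation $f_r$ gives
\[
g_r=e^{r\Delta/2}\E[\nabla f\mid\psi_r]-\Cov(f,e^{r\Delta/2}\nabla V\mid\psi_r).
\]
Pair this with $g_r$ and take expectations. The first term becomes $\E_{\nu_\eps}\langle\nabla f,X\rangle$, where $X(\ph)=e^{r\Delta/2}\E[g_r(\psi_r)\mid\ph]$. We have $\E|X|^2\le I(r)$. By Lemma \ref{smooth}(a),(c) and $|f|\le1$, we also have $\|X\|_{BL}\le Cr_1^{-C}$. This bound does not involve the much larger derivatives of $f$. So all the error terms in Proposition \ref{ward} tend to zero, and the first term is at most $(A+o(1))I(r)^{1/2}+o(1)$.

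For the second term use \eqref{covb}, noting that $\log1/\eps\le r^{-1/2}$. It is at most $CI(r)^{1/2}(r^{-1/2}T(r))^{1/2}$. Therefore, uniformly in $r\in[r_1,r_2]$,
\begin{equation}\label{key}
I(r)^{1/2}\le A+o(1)+C\big(r^{-1/2}T(r)\big)^{1/2}.
\end{equation}
Since $T'=I$, this implies $T'\le C+Cr^{-1/2}T$. By \eqref{start} and Gronwall's lemma, $T(r_2)\le Cr_2$. Inserting this in \eqref{key} gives $I(r_2)\le A^2+o(1)$.

Now fix $r\le r_0$. Lemma \ref{smooth}(a) gives $I(r)\le e^{C\sqrt r}A^2+o(1)$ and $T(r)\le Cr$ for small $\eps$. By Lemma \ref{smooth}(b),(c), the functions $\mathcal S_rf$ are bounded in $C^2$ uniformly in $\eps$, and
\[
\E_{\nu_\eps}|\nabla\mathcal S_rf|^2\le e^{C\sqrt r}A^2+o(1),\qquad\E_{\nu_\eps}(\mathcal S_rf-f)^2\le Cr.
\]
In the first bound we may replace $\nu_\eps$ by $\nu$. In the second we may replace it by $\mu$, using Proposition \ref{static}, and then replace $f(\ph_\eps)$ by $F$. This proves (II).
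\end{proof}

\section{Asymptotics of the transfer matrix}\label{sasym}

\subsection{Definitions and an expansion for $P_j$}
Let $\lambda$ be a set of $n$ elements of $\Z+\frac12$ in $(-L/2,L/2)$, and put $c_k=2\cos(\pi k/L)$. Since $n$ is even, the Karlin--McGregor formula on the circle shows that $\det(e^{ik\eps X_i})_{k\in\lambda,\,1\le i\le n}$ is an eigenfunction of the transfer matrix, with eigenvalue $\prod_{k\in\lambda}c_k$. The ground state is $\lambda_0=\{|k|<N\}$, which is exactly where $c_k>1$. Dividing by it gives an orthonormal basis $e_\lambda$ of $L^2(\varpi)$, and
\begin{equation}\label{spec}
P_j(\eta,\eta')=\sum_\lambda\rho_\lambda^j\,e_\lambda(\eta)\overline{e_\lambda(\eta')},\qquad\rho_\lambda=\exp\Big(-\sum_{k\in\lambda\triangle\lambda_0}|\log c_k|\Big).
\end{equation}
Define the energy $E(\lambda)=\sum_{k\in\lambda\triangle\lambda_0}\big||k|-N\big|$. Then
\begin{equation}\label{count}
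\rho_\lambda\le e^{-c\eps E(\lambda)},\qquad\sum_\lambda e^{-vE(\lambda)}\le e^{C/v}\quad(v>0).
\end{equation}

Let $\zeta=e^{i\theta}$. A state with $E\le N/4$ is described by a charge $q\in\Z$ and two partitions $\alpha,\beta$. The occupied values of $a=|k|-N$ near $k=N$ are $q+\alpha_i-i+\frac12$, and near $k=-N$ they are $-q+\beta_i-i+\frac12$. Its energy is $q^2+|\alpha|+|\beta|$. The function $e_\lambda$ is a character of $U(n)$. Koike's formula \cite{Ko} expresses it as $\zeta^q\sum_\xi(-1)^{|\xi|}s_{\alpha/\xi}\,\overline{s_{\beta/\xi'}}$. By the dual Cauchy identity, this is
\begin{equation}\label{wick}
e_\lambda=\zeta^q\exp\Big(-\sum_kk\,\partial_{p_k}\partial_{\bar p_k}\Big)\,s_\alpha(p)\,s_\beta(\bar p),
\end{equation}
where $s_\alpha(p)$ is the Schur function written in power sums. The exponential is Wick ordering for $\gamma$. So the polynomials \eqref{wick} with $E\le D$ are also an orthonormal eigenbasis for the part of the Gaussian process with energy at most $D$. Their eigenvalues at time $v$ are $e^{-vE}$.

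Give $p_k,\bar p_k$ degree $k$ and $\zeta^{\pm1}$ degree one. Then
\begin{equation}\label{match}
\E_\varpi f=\E_\gamma f\quad\text{for every polynomial $f$ of degree at most }N.
\end{equation}
Indeed, after multiplication by the squared Vandermonde determinant, each variable $e^{i\eps X_i}$ has exponent less than $L$ in modulus. So the lattice sum equals the Haar integral over $U(n)$. Terms containing a nonzero power of $\zeta$ vanish by rotation invariance. For the others we use the theorem of \cite{DE}: the Haar moment of $\prod p_k^{a_k}\bar p_k^{b_k}$ is Gaussian when $\sum ka_k$ and $\sum kb_k$ are at most $n$.

The mass term has an equally exact description.

\begin{lemma}\label{vertex}
If $f$ is a polynomial of degree at most $4D$ in the first $D$ modes, then $\E_\varpi[\bar p_nf]=\E_\gamma[\cV f]$ for small $\eps$.
\end{lemma}

\begin{proof}
Write $f=\sum_q\zeta^qf_q(p,\bar p)$. Single out one hole, with $e^{i\eps X}=t$. The sum over the other holes is a Haar integral over $U\in U(n-1)$ with the extra weight
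\[
|\det(1-\bar tU)|^2=(-t)^{n-1}\,\overline{\det U}\,\det(1-\bar tU)^2.
\]
Since $n$ is even, $\E_\varpi[\bar p_nf]$ is the lattice average over $t$ of
\[
-\sum_qt^{q-1}\,\E_U\big[(\det U)^{q-1}\det(1-\bar tU)^2f_q(p_k+t^k,\bar p_k+\bar t^k)\big],
\]
where now $p_k=\Tr U^k$. By homogeneity in $U$, only $q=1,0,-1$ contribute, and the exponents of $t$ in these terms are $(q-1)n+O(D)$. For $q=0,-1$ they are not multiples of $L$, so the average vanishes. For $q=1$ the lattice average equals the integral over the circle.

In the term $q=1$, only the part of degree $O(D)$ of $\det(1-\bar tU)^2=\exp(-2\sum p_k\bar t^k/k)$ contributes. The expectation is therefore Gaussian, and this factor shifts $\bar p_k$ by $-2\bar t^k$. We obtain
\[
\E_\varpi[\bar p_nf]=-\int_0^{2\pi}\E_\gamma f_1(p_k+e^{ikx},\bar p_k-e^{-ikx})\frac{dx}{2\pi}.
\]
The Gaussian shift formula gives the same value for $\E_\gamma[\cV f]$, because $e^{i(\pi-\theta)}=-\bar\zeta$.
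\end{proof}

\subsection{Asymptotic analysis}
At low energy, \eqref{spec} and the expansion of $G_v$ differ only in their eigenvalues. A termwise comparison fails, since the terms can be exponentially larger than their sum. We instead write the correction as an operator which is small in the supremum norm on analytic functions.

\begin{proof}[Proof of Theorem \ref{llt}]
\emph{Truncation.} Regard $\theta,p_k,\bar p_k$ as independent complex variables. Let $\mathcal U$ be the polydisc of radius $D^{-3}$ about a moderate point. On $\mathcal U$, Mehler's formula gives $\sum_ee^{-vE}|e(Z)|^2\le\exp(Cw^{-3})$ for $v\ge w/2$, where $e$ runs over an orthonormal Gaussian eigenbasis. Call a quantity \emph{tiny} if it is $O(\exp(-cw^{-9}))$. Since $wD=w^{-9}$, the part of $G_v$ with $E>D$ is tiny for $v\ge w$. This holds pointwise on two such polydiscs, and also in $L^2(\gamma)$ in one variable. By \eqref{mehler}, tiny errors remain tiny after division by $G_v$.

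By \eqref{count}, $\sum_{E>D}\rho_\lambda^{w/\tau}|e_\lambda(\eta)|^2$ has tiny $\varpi$-mean. Call $\eta$ good if $|p_k|^2\le k/w$ for $k\le D$ and this sum is at most the square root of its mean. For good rows, the part of \eqref{spec} with $E>D$ is tiny, pointwise and in $L^2(\varpi)$ in one variable.

\emph{The eigenvalues.} Near either Fermi point,
\[
-\log c_k=-\log\big(2\cos(\pi/3+\pi a/L)\big)=\tau a+\sum_{r\ge2}\omega_r(\eps a)^r,\qquad|\omega_r|\le C^r.
\]
Let $\sum'_a$ denote the sum over occupied $a>0$ minus the sum over empty $a<0$, at both Fermi points. For $E\le D$ we have $\rho_\lambda^j=e^{-vE-x_\lambda}$, where
\[
x_\lambda=j\sum_{r\ge2}\omega_r\eps^r\sum\nolimits_a'a^r=O(\eps D^2).
\]
Let $\mathcal X$ multiply $e_\lambda$ by this series truncated at $r=D$, and put $\mathcal T=\sum_{i\le D}(-\mathcal X)^i/i!$. The eigenvalues of $\mathcal T$ differ from $e^{-x_\lambda}$ by at most $(C\eps D^2)^D$, which is tiny. So for good rows, $P_j$ equals $\mathcal T$ applied to the part of $G_v$ with $E\le D$, up to a tiny error.

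\emph{The operator $\mathcal X$.} The free field form of the Macdonald operator \cite{AMOS}, specialised to Schur functions, states that
\begin{multline*}
\oint_{|t|=1}\frac{dt}{2\pi it}\exp\Big(\sum_k\frac{1-e^{-sk}}kt^kp_k\Big)\exp\Big(-\sum_k(1-e^{sk})t^{-k}\partial_{p_k}\Big)s_\alpha\\
=2\sinh(s/2)\sum_{i\ge1}e^{s(\alpha_i-i+1/2)}\,s_\alpha.
\end{multline*}
The eigenvalue is continued analytically from $\re s>0$. For $|\alpha|\le D$ only $k\le D$ is needed. Conjugation by the Wick ordering in \eqref{wick} replaces $p_k$ by $p_k-k\partial_{\bar p_k}$. Compose the resulting operator with the translation $\theta\mapsto\theta-is$, which multiplies $e_\lambda$ by $e^{sq}$. Subtract the identity, divide by $2\sinh(s/2)$, and add the analogous operator for the other Fermi point. The result is an operator $\mathcal M(s)$ with eigenvalues $\sum'_ae^{sa}$.

Take $|s|=D^{-6}$. The translations in $\mathcal M(s)$ have size $O(D^{-5})$, and the multipliers are bounded on $\mathcal U$. So $\mathcal M(s)$ increases supremum norms by a factor at most $CD^6$, at a loss of $CD^{-5}$ in the radius of the polydisc. By Cauchy's formula,
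\[
\mathcal X=j\sum_{r=2}^D\omega_r\eps^r\,r!\oint_{|s|=D^{-6}}\frac{\mathcal M(s)}{s^{r+1}}\frac{ds}{2\pi i}.
\]
With the same loss of radius, $\mathcal X$ thus has norm at most
\[
CLD^6\sum_{r=2}^Dr!\,(C\eps D^6)^r\le C\eps D^{18}.
\]
The total loss in $D$ applications is less than $D^{-3}$. Hence, for any polynomial $F$ of energy at most $D$,
\begin{equation}\label{supn}
|\mathcal TF-F|\le C\eps D^{18}\sup_{\mathcal U}|F|\quad\text{at the centre of }\mathcal U.
\end{equation}

\emph{Parts (a) and (b).} The kernel $G_v$ is a sum, over windings of $\theta$, of explicit Gaussians. On $\mathcal U\times\mathcal U'$ its modulus is at most a constant times its value at the centre. So \eqref{supn} gives (a).

The conditional expectation in (b) equals $\E_\varpi[P_j(\eta,\cdot)\,\bar p_n\,P_{j'}(\cdot,\eta')]/P_{j+j'}(\eta,\eta')$. Since $|p_n|\le n$ and $|\cV|\le CD$, truncation at energy $D$ again causes tiny errors. By Lemma \ref{vertex}, the truncated numerator is obtained by applying the operators $\mathcal T$, for $j$ and $j'$, to the two variables of the truncation of $G_{v+v'}\cV_{v,v'}$. For each winding, the bridge expectation of $\cV$ is $O(1/w)$ times the average over $x$ of $e^{iH(x)}$, where $H$ is the harmonic interpolation of the two boundary fields. The imaginary part of $H$ is bounded on $\mathcal U\times\mathcal U'$. So there $|G_{v+v'}\cV_{v,v'}|$ is at most $C/w$ times the central value of $G_{v+v'}$. Now \eqref{supn} gives (b).

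\emph{Part (c).} Let $|q|,|\xi_k|\le N^{1/8}$. Expand $\zeta^q\exp(i\sum_k\re\bar\xi_kp_k)$ in $\xi$ to an even order close to $\sqrt N$. By \eqref{match}, applied also to the remainder, the two characteristic functions differ by $O(e^{-c\sqrt N})$. Add independent Gaussian noise of standard deviation $N^{-1/9}$ to each real coordinate. Fourier inversion shows that the two resulting laws are within $N^{CD}\exp(-cN^{1/36})$ in total variation. The noises exceed $\eps^{1/10}/4$ with probability at most $CD\exp(-cN^{1/45})$. Since $D\le\eps^{-1/1000}$, this proves (c).

\emph{Part (d).} The bound on the trace follows from \eqref{count}. A row has density $\sum_\lambda\rho_\lambda^L|e_\lambda|^2/\Tr P^L$ with respect to $\varpi$. The terms with $E>R\log1/\eps$ have total mass $O(\eps^{cR})$. The others have $L^2(\varpi)$ norm $O(\eps^{-CR})$, by \eqref{match} and Gaussian hypercontractivity. As $R$ is arbitrary, negligible events remain negligible. Finally, \eqref{match} gives $\varpi(|p_k|^2>k/w)\le e^{-c/w}$, so rows which are not good are negligible.
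\end{proof}

\appendix
\section{Moment bounds}

\begin{proof}[Proof of Lemma \ref{mom}]
Sum over the number of holes with a complex fugacity $t$, $|t|=1$, keeping antiperiodic boundary conditions. The partition function is $\mathcal Z_t=\prod_k(1+tc_k^L)$. It does not vanish, because $L|\log c_k|\ge c||k|-N|\ge c/2$. The same inequality shows that $|\mathcal Z_t|$ is at most a constant times the coefficient of $t^n$. Extracting this coefficient gives
\begin{equation}\label{mix}
|\E_{\tm}X|\le C\max_{|t|=1}|\E_tX|
\end{equation}
for polynomials $X$ in the hole indicators, where $\E_t$ is the normalised complex expectation. By Wick's theorem, as for periodic Schur processes \cite{Bo}, $\E_t$ is determinantal with kernel
\[
\mathcal K_t(x,y)=\frac1L\sum_ke^{ik\eps x}c_k^y\Big(\frac{tc_k^L}{1+tc_k^L}-1_{y>0}\Big),\qquad|y|<L.
\]
Estimating absolute values, and summing by parts in $k$, gives $|\mathcal K_t|\le C/(1+d)$, where $d$ is the lattice distance to the origin on the torus. For $|y|\le L/2$, the kernels for different $t$ differ by $O(1/L)$. For $|y|\le2$, they are within $O((1+|x|)/L)$ of the whole-plane kernel.

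(a) The variable $S_B$ is the linear statistic of a function $f=O(\eps)$ which is supported in $B$ and has sum zero on each row. Also $\|\eps1_B\mathcal K_t1_B\|_{HS}^2\le C|B|\log L$. The exponential bound follows from \eqref{mix}, the identity $\E_te^{pS_B}=\det(1+(e^{pf}-1)\mathcal K_t)$, and the inequality $|\det(1+A)|\le\exp(\re\Tr A+\frac12\|A\|_{HS}^2)$. The $k$th cumulant of $S_B$ is a linear combination of traces $\Tr(f^{k_1}\mathcal K_t\cdots f^{k_l}\mathcal K_t)$ with $\sum k_i=k$. It vanishes for $k=1$, and is $O((|B|\log L)^{k/2})$ otherwise. Applying \eqref{mix} to even powers proves $S_B\prec|B|^{1/2}$.

(b) Let $|j-j'|$ be the cyclic distance between indices. Then
\[
\|\eps1_{B_j}\mathcal K_t1_{B_{j'}}\|_{HS}\le h_{jj'}:=C\Big(\frac{u\log L}{1+|j-j'|}\Big)^{1/2}.
\]
A joint cumulant of the $S_{B_j}$ is bounded by a sum of cyclic products of the $h_{jj'}$. So the $k$th cumulant of $\sum_jS_{B_j}^2$ is bounded by sums over $j_1,\dots,j_k$ of products of $2k$ factors $h$ which form a connected graph on the $k$ indices. Keep the decay only along a spanning tree. For $k\ge2$ this gives
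\[
C_k(u\log L)^k\,u^{-1}u^{-(k-1)/2}\le C_k(u^{1/4}\log L)^k.
\]
The mean is $O(\log L)$, and it varies with $t$ by $O(u\log L)$. Now apply \eqref{mix}.

(c) The $\varpi$-probability of $\ell$ given consecutive holes is the Gram determinant of $1,t,\dots,t^{\ell-1}$ for a measure of mass less than one on the arc $|\arg t|\le2\pi/3$. This arc has capacity less than one. Comparison with its monic Chebyshev polynomials bounds the determinant by $Ce^{-c\ell^2}$. An interval with $\ell$ sites forces $\ell-1$ consecutive holes in the adjacent rows. So the first claim follows from Theorem \ref{llt}(d). Let $q_\ell$ be the whole-plane mean of $1_\ell$; it satisfies the same bound.

The indicator $1_\ell$ is a signed sum of at most $C^\ell$ products of $O(\ell)$ hole indicators in three consecutive rows. Its $\E_t$-mean is therefore $q_\ell+O((C\ell)^{C\ell}/L)$. A joint cumulant of $k$ such products is a sum over the permutations of their sites which connect all $k$ groups. Repeated sites only require subtracting $1$ from some entries between coincident sites. A connecting permutation defines a connected Eulerian graph on the groups. Since $1+d(a,c)\le(1+d(a,b))(1+d(b,c))$, an Euler circuit can be shortened to a cycle visiting each group once. For $k\ge2$, the $k$th cumulant of $\sum f1_\ell$ is thus at most
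\[
(Ck\ell)^{Ck\ell}\|f\|_\infty^k\sum_{a_1,\dots,a_k}\prod_{i\bmod k}\frac1{1+d(a_i,a_{i+1})}\le(Ck\ell)^{Ck\ell}\|f\|_\infty^k(CL^2\log L)^{k/2}.
\]
For fixed $k$ and $\ell\le\ell_*$, the prefactor is $\eps^{-o(1)}$. We conclude by \eqref{mix}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cmom}]
The exponential bound is part of Proposition \ref{pol}. Put $\Theta=C_\varrho\eps^{-1}e^{i\sqrt{4\pi}\varrho_\eps*\ph}$ and $d(x,x')=|x-x'|+\eps$. Then
\[
\E\prod_{i=1}^k\Theta(x_i)\overline{\Theta(x_i')}\le C_k\frac{\prod_{i<j}d(x_i,x_j)^2d(x_i',x_j')^2}{\prod_{i,j}d(x_i,x_j')^2}\le C_k'\sum_{\varsigma\in\mathfrak S_k}\prod_id(x_i,x'_{\varsigma(i)})^{-2}.
\]
The second inequality is the matching bound of \cite{LRV}. It follows by removing the closest pair of opposite charges and using the triangle inequality. Hence $\|S_B\|_{2k}\le C_k(|B|\log1/\eps)^{1/2}$, which proves (a).

For (b), put $v=u^{1/3}$ and $X_j=S_{B_j}^2$. Condition on the field outside the band of half-width $v$ around the $j$th strip. Let $H$ be the harmonic extension of $\sqrt{4\pi}\ph$ into this band. For $x,x'\in B_j$, the conditional mean of $\Theta(x)\Theta(x')$ is $O(v^{-2})$. That of $\Theta(x)\overline{\Theta(x')}$ is $e^{i(H(x)-H(x'))}$ times a deterministic factor which is $O(|x-x'|^{-2}+v^{-2})$. Only the real part enters $X_j$, and $H(x)-H(x')$ is Gaussian with standard deviation $O(|x-x'|/v)$. Replace its cosine by one. This shows that the conditional mean of $X_j$ is within $O(u^2/v^2)$ of a constant $a_j$ in every $L^k$. Also $\|X_j-a_j\|_k\le C_ku\log1/\eps$.

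Expand $\E(\sum_j(X_j-a_j))^k$ for even $k$. Call an index isolated if its strip is at distance more than $3v$ from those of the other indices. By the Markov property, all isolated factors may be replaced by their conditional means. There are $O(u^{-l}v^{l/2})$ choices for $l$ non-isolated indices. H\"older's inequality therefore bounds the moment by
\[
C_k\big(u/v^2+\sqrt v\log1/\eps\big)^k\le C'_k\big(u^{1/6}\log1/\eps\big)^k.
\]
This proves (b) with $c_\eps=\sum_ja_j=O(\log1/\eps)$.
\end{proof}

\end{document}
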